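\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\begin{document}

\title{\bf{Direct powers of groups without finite quotients}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}

\noindent
We prove that, if a finitely generated group $G$ has no non-trivial finite quotient, then its $n$-th direct power satisfies $d(G^n) \le C\, d(G) \log\log n$ for all $n \ge 3$. Here $d$ denotes the minimal number of generators and $C$ is an absolute constant. This is an exponential improvement on the logarithmic bound of Wiegold and Wilson, and it shows that there is a gap in the possible behaviours of $d(G^n)$: for every finitely generated group this sequence is linear, logarithmic, or $O(\log\log n)$.

\bigskip\noindent
We also give a criterion for the sequence to be bounded. We do not decide whether it is bounded for all finitely generated groups without finite quotients.

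\end{abstract}


\section{Introduction}

Let $G$ be a finitely generated group. We denote by $d(G)$ the least cardinality of a generating set of $G$, and by $G^n$ the direct product of $n$ copies of $G$. The sequence $(d(G^n))_{n \ge 1}$ is called the {\it growth sequence} of $G$. Recall that $G$ is {\it perfect} if $G=[G,G]$.

\bigskip\noindent
Growth sequences were introduced by Wiegold \cite{Wieg1} for finite groups, and their study for infinite groups was started in 1978 by Wiegold and Wilson \cite{WieWil1}. If $G$ is not perfect, then its growth sequence is linear. If $G$ is perfect, then
\[
d(G^n) \le d(G)\,\big(1+\lceil \log_2(n+1) \rceil\big)
\]
(see \cite{WieWil1}, and also \cite{Brids1}, Proposition 2.6), and this is the right order of magnitude as soon as $G$ has a non-trivial finite quotient. Further results can be found in \cite{SteWie1} and \cite{Erfan1}, analogues for other algebraic structures in \cite{QuiRus1} and \cite{KeKiSz1}, and a recent discussion in the introduction of \cite{CouFou1}.

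\bigskip\noindent
There remain the groups with no non-trivial finite quotient. They are perfect, so the logarithmic upper bound applies, but the counting argument that gives the lower bound does not. The problem is to determine how fast their growth sequences can increase. Wiegold and Wilson proved that $d(G^n) \le d(G)+1$ if $G$ is infinite and simple, and the same holds if some element of $G$ has infinite order in every non-trivial quotient (see \cite{WieWil1}, \cite{Brids1}). Wise \cite{Wise1} constructed a small cancellation group with constant growth sequence, and conjectured that the growth sequence of a non-trivial hyperbolic group is unbounded. For an arbitrary group without finite quotients, the best upper bound that I know of in the literature is the logarithmic one.

\bigskip\noindent
In this paper we prove that there is an absolute constant $C$ such that
\[
d(G^n) \le C\, d(G) \log\log n
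\]
for every finitely generated group $G$ with no non-trivial finite quotient and every $n \ge 3$ (see Theorem 6.1). In fact, it suffices that $G$ be perfect and have no non-trivial quotient of order at most $n$. Consequently, no finitely generated group has a growth sequence whose order lies strictly between $\log\log n$ and $\log n$ (see Corollary 6.2). This rules out, for instance, $(\log n)^a$ for all $0<a<1$, and $(\log\log n)^b$ for all $b>1$. The result falls short of a complete solution of the problem: I do not know whether a group without finite quotients can have an unbounded growth sequence.

\bigskip\noindent
The proof rests on the following notion. Say that a family $(f_1, \dots, f_n)$ of points of $G^k$ has {\it multiplicity at most $m$} if, for every maximal normal subgroup $M$ of $G$, the fibres of the map
\[
\{1, \dots, n\} \to (G/M)^k, \quad i \mapsto f_i \bmod M,
\]
have at most $m$ elements. Call the family {\it separated} if it has multiplicity at most $1$, and let $\kappa(n)$ be the least $k \ge 1$ such that $G^k$ contains a separated family of $n$ points. For a perfect group, $\kappa(n)$ differs from $d(G^n)$ by at most $d(G)$. This is recalled in Section 2.

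\bigskip\noindent
The main step is to show that, if $G$ is perfect and $G^h$ contains a family of $n$ points of multiplicity at most $m$, then
\[
\kappa(n) \le \kappa(m)+h+4\,d(G)
\]
(see Theorem 4.1). One would like to label the elements of each fibre with the points of a separated family of size $m$. The difficulty is that the fibres depend on $M$, and there may be infinitely many $M$. We first solve a piecewise linear version of the labelling problem, and then convert this solution into one given by group words, by means of the extension property of Kan complexes. The simplicial group used for this is modelled on the simplicial ring of Karoubi--Villamayor $K$-theory (see \cite{Weibe1}, Chapter IV, \S\ 11), and the transformations of Section 3 imitate the elementary automorphisms of affine space.

\bigskip\noindent
The second step is to find, for large $n$, a family of $n$ words which has multiplicity at most $n^\beta$ in all large quotients of the free group simultaneously, where $\beta<1$ is an absolute constant (see Theorem 5.1). Here we use the derandomized squaring of Rozenman and Vadhan \cite{RozVad1}. The fact that constructions of this kind work independently of the size of the set acted upon was exploited earlier by Hoza, Pyne and Vadhan \cite{HoPyVa1}. The two steps are combined in Section 6.


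\section{Separated families}

In Sections 2, 3 and 4, $G$ is a non-trivial finitely generated perfect group. We set $d=d(G) \ge 2$ and fix a generating tuple $s=(s_1, \dots, s_d) \in G^d$. Tuples are multiplied coordinatewise, and a trivial tuple is denoted by $1$. We write $[n]=\{1, \dots, n\}$. Since $G$ is finitely generated, each of its proper normal subgroups lies in a maximal one.

\bigskip\noindent
This section contains two results. The first is essentially the argument of \cite{WieWil1}. The second provides a substitute for partitions of unity.

\bigskip\noindent
{\bf Proposition 2.1.} {\it
\begin{enumerate}
\item The function $\kappa$ is finite and non-decreasing, $\kappa(nn') \le \kappa(n)+\kappa(n')$, and $\kappa(d) \le 2d$.
\item We have $\kappa(n) \le d(G^n) \le \kappa(n)+d$.
\end{enumerate}}

\bigskip\noindent
{\bf Proposition 2.2.} {\it Let $(f_1, \dots, f_n)$ be a family in $G^h$ of multiplicity at most $m$, where $m \le n$. Let $V$ be the set of $m$-element subsets of $[n]$, with any total order. Then there exist $p_{J,i} \in G^d$, for $J \in V$ and $i \in [n]$, such that
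\begin{enumerate}
\item $p_{J,i}=1$ if $i \notin J$;
\item the ordered product $\prod_{J \in V} p_{J,i}$ equals $s$ for all $i$;
\item if $f_i \equiv f_l$ modulo a normal subgroup $M$ of $G$, then $p_{J,i} \equiv p_{J,l}$ modulo $M$ for all $J$.
\end{enumerate}}

\bigskip\noindent
We need some terminology. A {\it $G$-group} is a group $R$ with a homomorphism $G \to R$, and morphisms of $G$-groups commute with these homomorphisms. An element of $G$ and its image in $R$ are denoted by the same letter. We denote by $R^0$ the normal closure in $R$ of the image of $G$. If $x=(x_1, \dots, x_k)$ is a tuple of variables, then $R[x]$ is the free product of $R$ with the free group on $x$. It is a $G$-group, and each $w \in R[x]$ has a value $w(a) \in R$ at each point $a \in R^k$.

\bigskip\noindent
Two points $a,b \in R^k$ are said to be {\it apart} if every normal subgroup of $R$ modulo which they are congruent contains the image of $G$. Morphisms of $G$-groups send points that are apart to points that are apart. Points that are apart are distinct, unless the image of $G$ is trivial. A family in $G^k$ is separated if and only if its points are pairwise apart.

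\bigskip\noindent
{\bf Lemma 2.3.} {\it Let $P,K_1, \dots, K_r$ be normal subgroups of a group $H$, and let $\Delta$ be a perfect subgroup of $H$. If $\Delta \subset K_iP$ for all $i$, then $\Delta \subset (K_1 \cap \dots \cap K_r)P$, an empty intersection being equal to $H$.}

\bigskip\noindent
{\bf Proof.} For $r=2$ we have $\Delta=[\Delta,\Delta] \subset [K_1,K_2]P \subset (K_1 \cap K_2)P$. The general case follows by induction.
\qed

\bigskip\noindent
{\bf Lemma 2.4.} {\it Let $R$ be a $G$-group, let $a_0 \in R^k$ be apart from each of $a_1, \dots, a_r \in R^k$, and let $g \in G$. Then there exists $w \in R[x]$ such that $w(a_0)=g$ and $w(a_i)=1$ for $1 \le i \le r$.}

\bigskip\noindent
{\bf Proof.} Let $K_i$ be the kernel of the evaluation $R[x] \to R$ at $a_i$. For $i \ge 1$, the values at $a_0$ of the elements of $K_i$ form a normal subgroup of $R$. Since $x_j a_{i,j}^{-1} \in K_i$ for all $j$, the points $a_0$ and $a_i$ are congruent modulo this subgroup, which therefore contains the image of $G$. So, the image of $G$ in $R[x]$ lies in $K_iK_0$ for all $i \ge 1$. By Lemma 2.3, it lies in $(K_1 \cap \dots \cap K_r)K_0$.
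\qed

\bigskip\noindent
{\bf Proof of Proposition 2.1.} A subfamily of a separated family is separated, and so is the Cartesian product of two separated families. For $1 \le i \le d$, let $f_i \in G^{2d}$ consist of $i$ trivial entries, followed by $s$, followed by $d-i$ trivial entries. Let $M$ be a maximal normal subgroup and let $j$ be the least index such that $s_j \notin M$. The first entry of $f_i$ outside $M$ is in position $i+j$. Hence $(f_1, \dots, f_d)$ is separated. This proves (1).

\bigskip\noindent
A family $(f_1, \dots, f_n)$ in $G^k$ is an $n \times k$ array, whose $k$ columns are elements of $G^n$. If $f_i \equiv f_l$ modulo $M$ with $i \ne l$, then all the columns lie in the proper subgroup $\{g \in G^n;\ g_i \equiv g_l \bmod M\}$. So, the family is separated if its columns generate $G^n$, and $\kappa(n) \le d(G^n)$. On the other hand, the columns together with the diagonal copy of $G$ generate the subgroup
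\[
H=\{(w(f_1), \dots, w(f_n));\ w \in G[x]\}\,.
\]
If the family is separated, then $H$ contains each of the $n$ factors by Lemma 2.4. Thus $d(G^n) \le \kappa(n)+d$.
\qed

\bigskip\noindent
{\bf Proof of Proposition 2.2.} Define $H \subset G^n$ as in the previous proof, and let $\Delta \subset H$ be the diagonal copy of $G$. Let $K_i$ be the kernel of the $i$-th projection $H \to G$, and set $H_J=\bigcap_{i \notin J} K_i$ for $J \in V$. These are normal subgroups of $H$. Let $L$ be the product of the $H_J$'s.

\bigskip\noindent
Suppose that $\Delta \not\subset L$. As $\Delta$ is finitely generated, Zorn's lemma gives a normal subgroup $P \supset L$ of $H$ which is maximal among those not containing $\Delta$. Set $I=\{i;\ K_i \subset P\}$. By maximality, $\Delta \subset K_iP$ for all $i \notin I$. If $I$ were contained in some $J \in V$, then Lemma 2.3 would give $\Delta \subset H_JP=P$. Hence $|I|>m$.

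\bigskip\noindent
Identify $\Delta$ with $G$, and choose a maximal normal subgroup $M$ of $G$ containing $P \cap \Delta$. Let $g=(g_1, \dots, g_n) \in H$ and $i,l \in I$. Modulo $P$, the element $g$ is congruent both to $(g_i, \dots, g_i)$ and to $(g_l, \dots, g_l)$, thus $g_i \equiv g_l$ modulo $M$. Applying this to the columns of the family, we see that the points $f_i$, $i \in I$, are all congruent modulo $M$. This contradicts the hypothesis on the multiplicity.

\bigskip\noindent
So, $\Delta \subset L$. For $1 \le j \le d$, write $(s_j, \dots, s_j)$ as an ordered product $\prod_{J \in V} g_{J,j}$ with $g_{J,j} \in H_J$. Let $p_{J,i}$ be the tuple formed by the $i$-th coordinates of $g_{J,1}, \dots, g_{J,d}$. Then (1) and (2) hold by construction, and (3) follows from the definition of $H$.
\qed


\section{Elementary transformations}

Let $R$ be a $G$-group. Define $E_k(R)$ to be the free product, over $1 \le j \le k$, of the groups
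\[
R[x_1, \dots, x_{j-1},x_{j+1}, \dots, x_k]^0\,.
\]
It acts on $R^k$ as follows: an element $w$ of the $j$-th factor multiplies the $j$-th coordinate of $a$ on the left by $w(a)$, and leaves the other coordinates unchanged. The group and its action are functorial in $R$. In particular, the action preserves congruence modulo any normal subgroup of $R$, so it preserves the relation of being apart.

\bigskip\noindent
In this section we fix $m \ge 2$ and set $k=\kappa(m)$. Our goal is the following result, which turns a separated family into a long chain of paths.

\bigskip\noindent
{\bf Proposition 3.1.} {\it Let $u$ be a $d$-tuple of variables. There exist $\gamma_0, \dots, \gamma_{4m-5} \in (G[u]^0)^{k+3d}$ with the following properties.
\begin{enumerate}
\item $\gamma_\alpha(s)=\gamma_{\alpha+1}(1)$ for $0 \le \alpha<4m-5$.
\item If $R$ is a $G$-group, $u,u' \in R^d$, and $|\alpha-\beta| \ge 3$, then $\gamma_\alpha(u)$ and $\gamma_\beta(u')$ are apart.
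\end{enumerate}}

\bigskip\noindent
Two lemmas are needed. In both, $z$ is a $d$-tuple of variables.

\bigskip\noindent
{\bf Lemma 3.2.} {\it Let $R$ be a $G$-group and let $g \in R^0$. Then there exists $\tilde g \in R[z]^0$ such that $\tilde g(1)=1$ and $\tilde g(s)=g$.}

\bigskip\noindent
{\bf Proof.} The elements $g$ for which $\tilde g$ exists form a normal subgroup of $R$, so we may assume that $g$ comes from $G$. As $G$ is perfect, we can write $g=\prod_i [a_i,w_i(s)]$, where $a_i \in G$ and the $w_i$ are words in $z$ without constants. Take $\tilde g=\prod_i [a_i,w_i(z)]$.
\qed

\bigskip\noindent
In particular, we can fix $\lambda \in (G[z]^0)^d$ such that $\lambda(1)=1$ and $\lambda(s)=s$.

\bigskip\noindent
{\bf Lemma 3.3.} {\it Let $R$ be a $G$-group, and let each of the points $a,b \in (R^0)^l$ be apart from each of the points $a_1, \dots, a_r \in R^l$. Then some element of $E_{l+d}(R)$ sends $(a,1) \in R^l \times R^d$ to $(b,1)$ and fixes every $(a_i,1)$.}

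\bigskip\noindent
{\bf Proof.} By Lemma 2.4, there exist $w,w' \in R[x]^d$ such that $w(a)=w'(b)=s$ and $w(a_i)=w'(a_i)=1$ for all $i$. Replacing them by $\lambda(w)$ and $\lambda(w')$, we may assume that their coordinates lie in $R[x]^0$. By Lemma 3.2, there exists $v \in (R[z]^0)^l$ such that $v(1)=1$ and $v(s)=ba^{-1}$. It suffices to apply, in this order, the transformations
\[
(x,z) \mapsto (x,w(x)z)\,, \quad (x,z) \mapsto (v(z)x,z)\,, \quad (x,z) \mapsto (x,w'(x)^{-1}z)\,.
\]
\qed

\bigskip\noindent
{\bf Proof of Proposition 3.1.} Take a separated family of $m$ points in $G^k$ and append $1 \in G^d$ to each point. We obtain a separated family $c_0, \dots, c_{m-1}$ in $G^{k+d}$. For $0 \le a \le m-2$, Lemma 3.3 gives $e_a \in E_{k+d}(G)$ which sends $c_a$ to $c_{a+1}$ and fixes $c_b$ for $b \ne a,a+1$. Then $e=e_0e_1 \cdots e_{m-2}$ sends $c_a$ to $c_{a+1}$ for all $a \le m-2$.

\bigskip\noindent
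Write $e$ as a product of elements of the free factors of $E_{k+d}(G)$ and apply Lemma 3.2 to each of them. This gives $T \in E_{k+d}(G[z])$ such that $T(1)=1$ and $T(s)=e$. Set $v=\lambda(u)$ and, for $0 \le a \le m-2$, define
\begin{align*}
\gamma_{4a}(u)&=(T(v)c_a,\ v,\ 1)\,, & \gamma_{4a+1}(u)&=(c_{a+1},\ s,\ v)\,,\\
\gamma_{4a+2}(u)&=(c_{a+1},\ sv^{-1},\ s)\,, & \gamma_{4a+3}(u)&=(c_{a+1},\ 1,\ sv^{-1})\,.
\end{align*}
All the coordinates lie in $G[u]^0$, and (1) is immediate.

\bigskip\noindent
To prove (2), it suffices, after passing to a quotient of $R$, to show the following: if the image of $G$ in $R$ is non-trivial and $\gamma_\alpha(u)=\gamma_\beta(u')$, then $|\alpha-\beta| \le 2$. In such a group we have $s \ne 1$, and the points $c_a$ are distinct. Set $a=\lfloor \alpha/4 \rfloor$, $b=\lfloor \beta/4 \rfloor$, $v=\lambda(u)$, and $v'=\lambda(u')$. Up to exchanging $\alpha$ and $\beta$, there are five cases.
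\begin{itemize}
\item If $\alpha \ne 4a$ and $\beta \ne 4b$, then $c_{a+1}=c_{b+1}$, thus $a=b$ and $|\alpha-\beta| \le 2$.
\item If $\alpha=4a$ and $\beta=4b$, then $v=v'$. As $T(v)$ acts bijectively, $c_a=c_b$, thus $\alpha=\beta$.
\item If $\alpha=4a$ and $\beta=4b+1$, then $v=s$, thus $c_{a+1}=c_{b+1}$ and $\beta=\alpha+1$.
\item If $\alpha=4a$ and $\beta=4b+2$, then $s=1$, which is excluded.
\item If $\alpha=4a$ and $\beta=4b+3$, then $v=1$, thus $c_a=c_{b+1}$ and $\alpha=\beta+1$.
\end{itemize}
\qed

\bigskip\noindent
From now on we set $k'=k+4d$ and append $d$ trivial coordinates to each $\gamma_\alpha$, so that it takes its values in $R^{k'}$. Note that $3m-3 \le 4m-5$. For $1 \le j \le m$ and a $G$-group $R$, let $O_j(R) \subset (R^{k'})^j$ be the orbit of
\[
b_j=(\gamma_0(1),\gamma_3(1), \dots, \gamma_{3j-3}(1))
\]
under the diagonal action of $E_{k'}(R)$.

\bigskip\noindent
{\bf Corollary 3.4.} {\it
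\begin{enumerate}
\item If $u_1, \dots, u_j \in R^d$ and $\alpha_{r+1} \ge \alpha_r+3$ for all $r<j$, then $(\gamma_{\alpha_1}(u_1), \dots, \gamma_{\alpha_j}(u_j))$ belongs to $O_j(R)$.
\item A subsequence of length $j' \ge 1$ of an element of $O_j(R)$ belongs to $O_{j'}(R)$.
\item The $j$ points of an element of $O_j(R)$ are pairwise apart.
\end{enumerate}}

\bigskip\noindent
{\bf Proof.} For (1), replace successively, for $r=1, \dots, j$, the $r$-th point by $\gamma_{3r-3}(1)$. Since $\alpha_r \ge 3r-3$, both $\alpha_r$ and $3r-3$ differ by at least $3$ from each of $0,3, \dots, 3r-6,\alpha_{r+1}, \dots, \alpha_j$. By Proposition 3.1 and Lemma 3.3, each replacement is therefore effected by an element of $E_{k'}(R)$. It is enough to check (2) and (3) for $b_j$, and there they follow from (1) and from Proposition 3.1, respectively.
\qed


\section{Families of small multiplicity}

{\bf Theorem 4.1.} {\it Let $2 \le m \le n$, and assume that $G^h$ contains a family of $n$ points of multiplicity at most $m$. Then
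\[
\kappa(n) \le \kappa(m)+h+4d\,.
\]}

\noindent
Together with Proposition 2.1, this gives the following criterion.

\bigskip\noindent
{\bf Corollary 4.2.} {\it The growth sequence of $G$ is bounded if and only if there exist $h$ and $m$ such that $G^h$ contains arbitrarily large families of multiplicity at most $m$.}

\bigskip\noindent
The proof uses three standard facts of homotopy theory.

\bigskip\noindent
{\bf Proposition 4.3.} {\it
\begin{enumerate}
\item {\rm (\cite{May1}, Theorem 17.1, Lemma 18.2 and Proposition 7.5).} The simplicial set of cosets of a simplicial subgroup in a simplicial group is a Kan complex.
\item {\rm (\cite{GoeJar1}, Chapter I, \S\ 11).} If an inclusion $B \subset D$ of simplicial sets is a weak homotopy equivalence, then every simplicial map from $B$ to a Kan complex extends to $D$.
\item {\rm (\cite{Bjorn1}, Theorem 10.6).} If a finite simplicial complex is covered by a family of subcomplexes all of whose non-empty intersections are contractible, then it is homotopy equivalent to the nerve of the family.
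\end{enumerate}}

\bigskip\noindent
A simplicial complex with totally ordered vertices will be regarded as a simplicial set. A map from it to a simplicial set is then a choice of an image for each simplex, compatible with the face maps.

\bigskip\noindent
{\bf Proof of Theorem 4.1.} We keep the notation $k'=\kappa(m)+4d$, $\gamma_\alpha$, $b_j$ and $O_j(R)$ of Section 3.

\bigskip\noindent
For $q \ge 0$, let $t_0, \dots, t_q$ be $d$-tuples of variables, and let $R_q$ be the quotient of $G[t_0, \dots, t_q]$ by the $d$ relations
\[
t_0t_1 \cdots t_q=s\,.
\]
A non-decreasing map $\theta: \{0, \dots, p\} \to \{0, \dots, q\}$ induces a morphism of $G$-groups $R_q \to R_p$, which sends $t_b$ to the ordered product of the $t_a$ with $\theta(a)=b$. This makes $R_\bullet$ a simplicial group. The $b$-th face map sends $t_b$ to $1$ and renumbers the other variables. Let $A$ be the simplicial set $(R_\bullet)^{k'}$, and let $O_j=O_j(R_\bullet) \subset A^j$.

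\bigskip\noindent
{\bf Assertion 1.} {\it For $1 \le j \le m$, the simplicial set $O_j$ is a Kan complex.}

\bigskip\noindent
The coordinates of $b_j$ lie in $G$, so all the structure maps send $b_j$ to $b_j$. Hence its stabilizers form a simplicial subgroup of $E_{k'}(R_\bullet)$, and $O_j$ is the corresponding simplicial set of cosets. We apply Proposition 4.3(1).

\bigskip\noindent
Let $V$ be the set of $m$-element subsets of $[n]$, and let $\Sigma$ be a geometric simplex with vertex set $V$. For a non-empty $I \subset [n]$, let $\Sigma_I$ be the face spanned by the vertices $J \supset I$. It is non-empty if and only if $|I| \le m$. We write $\Sigma_i$ and $\Sigma_{il}$ when $I=\{i\}$ and $I=\{i,l\}$, and similarly for the other objects indexed by $I$. Let $r_i: \Sigma_i \to [0,3m-3]$ be the affine function given on the vertices by
\[
r_i(J)=3\,|\{j \in J;\ j<i\}|\,.
\]
If $i<l$, then $r_l \ge r_i+3$ on $\Sigma_{il}$, since this holds at its vertices.

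\bigskip\noindent
Let $K$ be an iterated barycentric subdivision of $\Sigma$, and let $K_I$ be the subcomplex which subdivides $\Sigma_I$. We take $K$ so fine that, for all $i$, the function $r_i$ varies by less than $1$ on each simplex of $K_i$. Order totally the vertices of $K$. This also orders $V$. Let $D$ be the abstract simplicial complex in which every non-empty set of vertices of $K$ is a simplex, and let $D_I$ be the full subcomplex on the vertices of $K_I$. We have
\[
K \subset D\,, \qquad K \cap D_I=K_I\,, \qquad D_I \cap D_{I'}=D_{I \cup I'}\,.
\]

\noindent
Let $L$ be a subcomplex of $D$. A {\it labelling} of $L$ is a collection of simplicial maps $y_i: L \cap D_i \to A$, $i \in [n]$, such that $(y_i)_{i \in I}$ maps $L \cap D_I$ into $O_{|I|}$ whenever $1 \le |I| \le m$. Here the elements of $I$ are listed in increasing order.

\bigskip\noindent
{\bf Assertion 2.} {\it The complex $K$ has a labelling.}

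\bigskip\noindent
Let $\sigma=(v_0< \dots <v_q)$ be a simplex of $K_i$, and let $\alpha=\alpha_i(\sigma)$ be the least of the integers $\lfloor r_i(v_a) \rfloor$. Each of these integers equals $\alpha$ or $\alpha+1$. Let $u \in (R_q)^d$ be the ordered product of the $t_a$ such that $\lfloor r_i(v_a) \rfloor=\alpha+1$, and set
\[
y_i(\sigma)=\gamma_\alpha(u)\,.
\]
Let $\tau$ be a face of $\sigma$. If $\alpha_i(\tau)=\alpha$, then the face map sends $u$ to the analogous product for $\tau$. Otherwise, $\lfloor r_i \rfloor$ equals $\alpha+1$ at all the vertices of $\tau$, the face map sends $u$ to $s$, and $\gamma_\alpha(s)=\gamma_{\alpha+1}(1)=y_i(\tau)$. In both cases $y_i(\sigma)$ is sent to $y_i(\tau)$, so $y_i$ is simplicial.

\bigskip\noindent
If $\sigma$ lies in $K_I$ and $i<l$ belong to $I$, then the inequality $r_l \ge r_i+3$ gives $\alpha_l(\sigma) \ge \alpha_i(\sigma)+3$. By Corollary 3.4(1), it follows that $(y_i(\sigma))_{i \in I}$ lies in $O_{|I|}$.

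\bigskip\noindent
{\bf Assertion 3.} {\it The complex $D$ has a labelling.}

\bigskip\noindent
Enumerate the sets $I$ with $1 \le |I| \le m$ by non-increasing cardinality. Starting from $K$, we add the subcomplexes $D_I$ one at a time in this order, and extend the labelling at each step. This is enough, because a labelling of $D$ involves only the $D_i$'s.

\bigskip\noindent
Let $L$ be the complex obtained just before $D_I$ is added. No set which precedes $I$ is contained in $I$, and every set of cardinality $|I|+1 \le m$ precedes $I$. Hence
\[
B:=L \cap D_I=K_I \cup \bigcup_{l \notin I} D_{I \cup \{l\}}\,.
\]
Consider the cover of $B$ by the non-empty terms of this union. Every intersection of members of the cover is of the form $K_{I'}$ or $D_{I'}$, so it is empty or contractible. Moreover, if $D_{I'}$ is such an intersection and is non-empty, then $K_I \cap D_{I'}=K_{I'}$ is non-empty. Thus the nerve is a cone with apex $K_I$, and $B$ is contractible by Proposition 4.3(3).

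\bigskip\noindent
The complex $D_I$ is contractible, too. By Assertion 1 and Proposition 4.3(2), the map $(y_i)_{i \in I}: B \to O_{|I|}$ extends to $D_I$. A simplex of $D_I$ outside $B$ belongs to $D_i$ if and only if $i \in I$. So, this extension defines every $y_i$ on $(L \cup D_I) \cap D_i$, and the result is a labelling by Corollary 3.4(2).

\bigskip\noindent
{\bf Assertion 4.} {\it The set $G^{h+k'}$ contains a separated family of $n$ points.}

\bigskip\noindent
Let $(f_1, \dots, f_n)$ be the given family in $G^h$, let $(p_{J,i})$ be as in Proposition 2.2, and let $(y_i)$ be a labelling of $D$. For $1 \le |I| \le m$, the set $\sigma_I=\{J \in V;\ J \supset I\}$ is a simplex of $D_I$. Write $R(I)$ for the group $R_q$, where $q=\dim \sigma_I$, with its variables $t_J$ indexed by $J \in \sigma_I$. By Proposition 2.2(1) and (2), there is a morphism of $G$-groups
\[
\varphi_i: R(\{i\}) \to G\,, \quad t_J \mapsto p_{J,i}\,.
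\]
Set $g_i=\varphi_i(y_i(\sigma_i)) \in G^{k'}$. We show that the family $((f_i,g_i))_{i \in [n]}$ is separated.

\bigskip\noindent
Let $M$ be a maximal normal subgroup, and let $i<l$ be such that $f_i \equiv f_l$ modulo $M$. By Proposition 2.2, the tuples $p_{J,i}$ and $p_{J,l}$ have the same image in $(G/M)^d$, and this image is trivial unless $J$ contains both $i$ and $l$. Sending $t_J$ to this image, we obtain a morphism
\[
\psi: R(\{i,l\}) \to G/M\,.
\]
The reduction of $\varphi_i$ modulo $M$ is the face map $R(\{i\}) \to R(\{i,l\})$ followed by $\psi$, and likewise for $\varphi_l$. Since $y_i$ and $y_l$ are simplicial, the images of $g_i$ and $g_l$ in $(G/M)^{k'}$ are $\psi(y_i(\sigma_{il}))$ and $\psi(y_l(\sigma_{il}))$. The pair $(y_i(\sigma_{il}),y_l(\sigma_{il}))$ belongs to $O_2$, so its two points are apart by Corollary 3.4(3). Their images under $\psi$ are therefore distinct, that is, $g_i \not\equiv g_l$ modulo $M$.
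\qed


\section{Well-spread words}

Let $F$ be the free group with basis $s_1, \dots, s_d$, where $d \ge 2$. This section is independent of the previous ones. Its purpose is to prove the following.

\bigskip\noindent
{\bf Theorem 5.1.} {\it There is an absolute constant $c$ with the following property. For every $0<\delta \le 1/4$, there exists a sequence $(a_1, \dots, a_N)$ in $F$, with $1 \le N \le (d/\delta)^c$, such that, for every finite or infinite quotient $Q$ of $F$ with $|Q|>4/\delta$, each element of $Q$ is the image of at most $2\delta N$ terms of the sequence.}

\bigskip\noindent
We use the existence of expanders in the form given by \cite{MaSpSr1}, Theorem 1.1.

\bigskip\noindent
{\bf Theorem 5.2 (Marcus, Spielman, Srivastava \cite{MaSpSr1}).} {\it Let $N \ge 2$ and $D \ge 3$. There exists a matrix $W$ which is the average of $D$ permutation matrices of size $N$, and whose restriction to the orthogonal complement of the constant vectors has norm at most $2\sqrt{D-1}/D$.}

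\bigskip\noindent
{\bf Proof of Theorem 5.1.} Let $Q$ be a quotient of $F$ with $|Q|>4/\delta$. Let $\pi$ denote the representation of $Q$, and of $F$, on $\ell^2(Q)$ by left translations, and let $\mathcal N$ be the von Neumann algebra that it generates. Let $\xi \in \ell^2(Q)$ be the characteristic function of $\{1\}$, and let $\tau(X)=\langle X\xi,\xi \rangle$ be the canonical trace of $\mathcal N$. Recall that, for projections $e,e' \in \mathcal N$ and $X \in \mathcal N$,
\[
\tau(e)+\tau(e')=\tau(e \vee e')+\tau(e \wedge e')\,, \qquad |\tau(Xe)| \le \|X\|\,\tau(e)\,.
\]
For a sequence $A=(a_1, \dots, a_N)$ in $F$, set $P_A=\frac1N \sum_i \pi(a_i)$. We say that $A$ is {\it $\theta$-good} if, for every such $Q$, there is a projection $e \in \mathcal N$ with $\tau(e) \ge 1-\delta$ and $\|P_Ae\| \le \theta$.

\bigskip\noindent
Assertion 1 below is a standard estimate on spectral measures (compare \cite{LyoOve1}). Assertions 2 and 3 adapt the construction of \cite{RozVad1}.

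\bigskip\noindent
{\bf Assertion 1.} {\it Set $\varepsilon=\delta^2/(64d)$. The sequence of length $4d$ formed by $s_1^{\pm1}, \dots, s_d^{\pm1}$ and $2d$ copies of $1$ is $(1-\varepsilon)$-good.}

\bigskip\noindent
The operator $P$ of this sequence satisfies $0 \le P \le 1$. Let $e$ be its spectral projection for the interval $[0,1-\varepsilon]$, and set $t=\tau(1-e)$. We have to show that $t \le \delta$. Suppose that $t>\delta$. The function $v=(1-e)\xi$ satisfies $\|v\|^2=v(1)=t$, and
\[
\sum_{j=1}^d \sum_{g \in Q} |v(s_jg)-v(g)|^2=4d\,\langle (1-P)v,v \rangle \le 4d\varepsilon t\,.
\]
The set $\{g;\ |v(g)| \ge t/2\}$ contains $1$ and has at most $4/t<|Q|$ elements. So, in the Cayley graph with edges $\{g,s_jg\}$, a shortest path from $1$ to the complement of this set has length at most $4/t$. The Cauchy--Schwarz inequality along this path gives
\[
\frac{t^2}{4} \le \frac4t \cdot 4d\varepsilon t=\frac{\delta^2}{4}\,,
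\]
a contradiction.

\bigskip\noindent
{\bf Assertion 2.} {\it Let $D \ge 4$ be an integer and set $\eta=2/\sqrt D$. If there is a $\theta$-good sequence of length $N \ge 2$, then there is a $((1-\eta)\theta^2+\eta)$-good sequence of length $DN$.}

\bigskip\noindent
Let $A=(a_1, \dots, a_N)$ be $\theta$-good and let $W$ be as in Theorem 5.2. Let $A'$ be the sequence which contains $DW_{ij}$ copies of $a_i^{-1}a_j$ for each pair $(i,j)$. Its length is $DN$. Let $\Pi$ be the $N \times N$ matrix with all entries equal to $1/N$. Considering separately the constant vectors and their orthogonal complement, we see that $\|W-(1-\eta)\Pi\| \le \eta$. The map
\[
U: \ell^2(Q) \to \ell^2(Q)^N\,, \quad v \mapsto N^{-1/2}(\pi(a_1)v, \dots, \pi(a_N)v)\,,
\]
is an isometry, and we have $P_{A'}=U^*(W \otimes 1)U$ and $P_A^*P_A=U^*(\Pi \otimes 1)U$. Hence
\[
\|P_{A'}-(1-\eta)P_A^*P_A\| \le \eta\,.
\]
Let $e'$ be the spectral projection of $P_A^*P_A$ for $[0,\theta^2]$. Then $\|P_{A'}e'\| \le (1-\eta)\theta^2+\eta$. Let $e$ be a projection with $\tau(e) \ge 1-\delta$ and $\|P_Ae\| \le \theta$. Every non-zero vector $v$ in the range of $1-e'$ satisfies $\|P_Av\|>\theta\|v\|$, thus $e \wedge (1-e')=0$. It follows that $\tau(e)+\tau(1-e') \le 1$, that is, $\tau(e') \ge \tau(e) \ge 1-\delta$.

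\bigskip\noindent
{\bf Assertion 3.} {\it There is a $\delta$-good sequence of length at most $(d/\delta)^c$, where $c$ is an absolute constant.}

\bigskip\noindent
Start with the sequence of Assertion 1 and apply Assertion 2 repeatedly with $D=1024$, so that $\eta=1/16$. As long as $\theta \ge 1/4$, a step replaces $1-\theta$ by
\[
\tfrac{15}{16}(1-\theta^2) \ge \tfrac{75}{64}(1-\theta)\,.
\]
After at most $1+\log_{75/64}(64d/\delta^2)$ steps we obtain a $(1/4)$-good sequence. As $d/\delta \ge 8$, its length is at most $(d/\delta)^{c_0}$ for an absolute constant $c_0$.

\bigskip\noindent
Next, set $\theta_i=2^{-1-2^i}$, so that $\theta_0=1/4$ and $\theta_{i+1}=2\theta_i^2$. Assertion 2, with $D=4\theta_i^{-4} \le 2^{10 \cdot 2^i}$, turns a $\theta_i$-good sequence into a $\theta_{i+1}$-good one. Let $r$ be the least index such that $\theta_r \le \delta$. If $r=0$, we are done. If $r \ge 1$, then $2^{2^{r-1}}<1/\delta$, so the first $r$ steps multiply the length by at most $2^{10 \cdot 2^r} \le \delta^{-20}$. We can take $c=c_0+20$.

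\bigskip\noindent
Finally, let $A$ be the sequence of Assertion 3, let $e$ be a corresponding projection, and let $g \in Q$. The proportion of terms of $A$ with image $g$ is
\[
\tau(\pi(g)^{-1}P_A) \le |\tau(\pi(g)^{-1}P_Ae)|+|\tau(\pi(g)^{-1}P_A(1-e))| \le \delta+\delta\,.
\]
\qed


\section{Growth sequences}

We can now prove the main result. Logarithms are natural.

\bigskip\noindent
{\bf Theorem 6.1.} {\it There is an absolute constant $C$ with the following property. Let $n \ge 3$, and let $G$ be a finitely generated perfect group with no non-trivial quotient of order at most $n$. Then
\[
d(G^n) \le C\,d(G)\log\log n\,.
\]
In particular, this holds for all $n \ge 3$ if $G$ is finitely generated and has no non-trivial finite quotient.}

\bigskip\noindent
{\bf Corollary 6.2.} {\it Let $G$ be a finitely generated group. Then exactly one of the following holds.
\begin{enumerate}
\item $G$ is not perfect, and $d(G^n)=\Theta(n)$.
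\item $G$ is perfect and has a non-trivial finite quotient, and $d(G^n)=\Theta(\log n)$.
\item $G$ has no non-trivial finite quotient, and $d(G^n)=O(\log\log n)$.
\end{enumerate}}

\bigskip\noindent
{\bf Proof of Theorem 6.1.} We may assume that $G$ is non-trivial, so that $d=d(G) \ge 2$. We may also assume that the constant $c$ of Theorem 5.1 is an integer and that $c \ge 2$. Set
\[
\beta=1-\frac{1}{2c}\,, \qquad \nu_0=(8d)^{2c}\,.
\]

\noindent
Let $\nu$ be an integer with $\nu_0 \le \nu \le n$, and set $\delta=d\,\nu^{-1/c}$. Then $\delta \le 1/4$ and $4/\delta \le 2\sqrt\nu \le n$, so every simple quotient of $G$ has order greater than $4/\delta$. Theorem 5.1 gives a family of $N \le \nu$ elements of $G$ of multiplicity at most $2\delta N$. Repeat it $\lceil \nu/N \rceil \le 2\nu/N$ times and keep the first $\nu$ terms. We obtain a family of $\nu$ elements of $G$ of multiplicity at most
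\[
4\delta\nu=4d\,\nu^{1-1/c} \le \nu^\beta\,.
\]
By Theorem 4.1, applied with $h=1$ and $m=\lfloor \nu^\beta \rfloor$, it follows that
\begin{equation}\label{eq1}
\kappa(\nu) \le \kappa(\lfloor \nu^\beta \rfloor)+4d+1\,.
\end{equation}

\noindent
Starting from $\nu=n$, apply \eqref{eq1} as long as $\nu \ge \nu_0$. Each step multiplies $\log\nu$ by at most $\beta \le \exp(-1/(2c))$, so there are at most $1+2c\log\log n$ steps. At the end we have $\nu<\nu_0 \le d^{8c}$, thus $\kappa(\nu) \le 8c\,\kappa(d) \le 16cd$ by Proposition 2.1(1). By Proposition 2.1(2), we conclude that
\[
d(G^n) \le d+16cd+(4d+1)(1+2c\log\log n)\,.
\]
Since $\log\log n \ge \log\log 3>0$, the right-hand side is at most $C\,d\log\log n$ for an absolute constant $C$.

\bigskip\noindent
For the last statement, note that a finitely generated group which is not perfect maps onto a cyclic group of prime order.
\qed

\bigskip\noindent
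{\bf Proof of Corollary 6.2.} The estimate in Case 3 is Theorem 6.1. The other two are those of \cite{WieWil1}, and we recall the argument. If $G$ is not perfect, then it maps onto a cyclic group of prime order, thus $n \le d(G^n) \le n\,d(G)$. If $G$ is perfect and has a non-trivial finite quotient, then it has a finite simple quotient $S$, thus $n \le |S|^{\kappa(n)}$. By Proposition 2.1, this gives $d(G^n) \ge \log n/\log|S|$, and the same proposition gives $d(G^n)=O(\log n)$.
\qed


\end{document}
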